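\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\IH}{\mathit{IH}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\res}{res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Holomorphic forms and odd cohomology of the moduli spaces of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the degrees below $19$ in which moduli spaces of K3 surfaces can carry holomorphic forms. Let $\F_{2d}$ be the moduli space of quasi-polarized K3 surfaces of degree $2d$. For every $d$, a smooth projective model of $\F_{2d}$ has no non-zero holomorphic $k$-form unless $k$ is $0$, $17$ or $19$. The cohomology of $\F_{2d}$ vanishes in all odd degrees up to $15$ and is of Tate type in all even degrees up to $16$. We construct holomorphic $17$-forms and show that their number tends to infinity with $d$. Hence $17$ is the first odd degree with non-zero cohomology for all large $d$.
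\end{abstract}

\section{Introduction}

The moduli space $\F_{2d}$ of quasi-polarized K3 surfaces of degree $2d$ is an orthogonal modular variety of dimension $19$. Its pluricanonical forms are scalar valued modular forms, and it is of general type for $d>61$ (see \cite{GHS}). Holomorphic forms of degree less than $19$ are birational invariants as well. They are vector valued modular forms of small weight, and much less is known about them.

The classification of cohomological representations \cite{VZ} implies that $H^k(\F_{2d})$ consists of classes of type $(k/2,k/2)$ if $k\leq 9$. In particular there are no odd classes and no holomorphic forms of positive degree in this range (cf.\ \cite{Ma}, chapter 9). In low degree the classes of type $(j,j)$ come from Noether--Lefschetz cycles \cite{BLMM}. For $d=1$ all Betti numbers are known \cite{KL,COP}.

In \cite{HM}, Horinaga and Ma found the first holomorphic forms of intermediate degree on orthogonal modular varieties. Their examples have dimension at least $25$. Their method needs a group which is hyperspecial at every prime, so among the spaces $\F_{2d}$ it applies only to $\F_2$, which is unirational. The purpose of this paper is to decide which intermediate degrees occur for K3 surfaces, with no restriction on $d$.

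Our results are as follows. Write $h^{k,0}(\F_{2d})$ for the dimension of the space of holomorphic $k$-forms on a smooth projective model of $\F_{2d}$. In section \ref{sec:vanishing} we prove two vanishing theorems (cf.\ Theorems \ref{thm:cohomology} and \ref{thm:forms}).
{\itshape
\begin{itemize}
\item Let $d\geq 1$ and $k\leq 16$. Then $H^k(\F_{2d},\Q)$ is zero if $k$ is odd, and is pure of Hodge type $(k/2,k/2)$ if $k$ is even.
\item Let $d\geq 1$. Then $h^{k,0}(\F_{2d})=0$ unless $k\in\{0,17,19\}$.
\end{itemize}}
\noindent In the last section we show that both are sharp in degree $17$ (cf.\ Theorem \ref{thm:existence}).
{\itshape
\begin{itemize}
\item We have $h^{17,0}(\F_{2d})\to\infty$ as $d\to\infty$. In particular $H^{17}(\F_{2d},\Q)\neq 0$ for all but finitely many $d$.
\end{itemize}}

The difficulty lies at the primes dividing $2d$, where the level is arbitrarily deep. We deal with them by means of Borcherds' relations among Heegner divisors. These show that the Hodge class is a combination of Heegner divisors which have good reduction at all primes dividing $2d$. It follows that the low degree cohomology of $\F_{2d}$ is unramified everywhere as a Galois module. By a theorem of Chenevier and Lannes, a class which is not of Tate type must then come from a level one cusp form of weight $12$, $16$ or $18$. The remaining cases in degree at most $16$ are excluded by a sign in Arthur's multiplicity formula, together with a local argument.

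Like \cite{BLMM} and \cite{HM}, we use the endoscopic classification \cite{Arthur,AGIKMS,Taibi}. Its last missing ingredient, the twisted weighted fundamental lemma, is supplied by the recent preprint \cite{HD} (see also \cite{GP}).

\section{Arthur parameters and the cohomology of the moduli space}\label{sec:arthur}

We first fix the notation and collect the results from the literature that we need.

Let $U$ be the hyperbolic plane and
\[
L=2U\oplus 2E_8\oplus\Z z,\qquad (z,z)=2d.
\]
This is an even lattice of signature $(19,2)$. Its discriminant group $L'/L$ is generated by $\gamma=z/2d$. Let $\D$ be the Hermitian symmetric domain of $L$. Then $\F_{2d}$ is the quotient of $\D$ by the discriminant kernel $\widetilde{\Or}{}^+(L)$.

Put $G=\SO(L\otimes\Q)$ and let $K=\prod K_p\subset G(\A_f)$ be the discriminant kernel of $\SO(L\otimes\widehat{\Z})$. Since
\begin{equation}\label{eq:local}
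L\otimes\Z_p\cong (10U\oplus\Z z)\otimes\Z_p,
\end{equation}
the group $G$ is split at every prime, and $K_p$ contains $\SO(10U\otimes\Z_p)$. Let $X$ be the Shimura variety of $G$ of level $K$. It is defined over $\Q$. The spinor norms of $K$ include $\widehat{\Z}^\times$, so $X(\C)=\Gamma\backslash\D$ with $\Gamma=\widetilde{\Or}{}^+(L)\cap\SO(L)$. Thus $\F_{2d}$ is a finite quotient of $X$, and it suffices to prove the vanishing theorems for $X$. As usual, statements about levels which are not neat are obtained by taking invariants.

Let $\IH^k$ be the intersection cohomology of the Baily--Borel compactification of $X$. The boundary has dimension $1$. Hence
\begin{equation}\label{eq:IH}
\IH^k\to H^k(X)\quad\text{is bijective for $k\leq 17$ and injective for $k=18$.}
\end{equation}
By the theorem of Looijenga and Saper--Stern, $\IH^k$ is the $L^2$-cohomology of $X$. The map \eqref{eq:IH} respects the resulting Hodge structure \cite{HZ}, and there is a decomposition under the Hecke algebra
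\[
\IH^k=\bigoplus_\pi \pi^K\otimes W^k(\pi).
\]
Here $\pi=\bigotimes\pi_p$ runs through the irreducible representations of $G(\A_f)$ with $\pi^K\neq0$. After choosing a prime $\ell$ and an isomorphism $\overline{\Q}_\ell\cong\C$, each $W^k(\pi)$ is a representation of the absolute Galois group of $\Q$.

A \emph{parameter} is a formal sum $\psi=\boxplus_i\,\sigma_i[b_i]$ of \emph{blocks} with the following properties.
\begin{itemize}
\item Each $\sigma_i$ is a self-dual cuspidal automorphic representation of $\GL_{n_i}$ over $\Q$, and $\sum n_ib_i=20$. It is symplectic if $b_i$ is odd and orthogonal if $b_i$ is even.
\item Let $u$ run through the entries of the infinitesimal character of $\sigma_i$, and let $v$ run through $\frac{b_i-1}2,\frac{b_i-3}2,\dots,\frac{1-b_i}2$. Taken over all $i$, the sums $u+v$ are the twenty numbers $\pm\frac12,\pm\frac32,\dots,\pm\frac{19}2$.
\end{itemize}
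Let $I_i\subset\{1,\dots,10\}$ be the set of $t$ for which $\frac{21}2-t$ comes from the $i$-th block, and let $e_i$ be the number of even elements of $I_i$. The motivic weight $w_i$ of $\sigma_i$ is twice the largest $u$. Note that
\begin{equation}\label{eq:weight}
w_i+b_i\leq 20.
\end{equation}
Let $s_i$ be the element of the centralizer of $\psi$ which is $-1$ on the $i$-th block and $1$ on the others. At each prime $p$ there is an Arthur packet $\Pi_{\psi_p}$. Each member $\pi_p$ comes with a character $\langle\cdot,\pi_p\rangle$ of the component group of the centralizer of $\psi_p$.

Each $\sigma_i$ is regular algebraic up to a twist. So there is a semisimple $\ell$-adic representation $r_i$ of dimension $n_i$ whose geometric Frobenius eigenvalues at almost all $p$ are $p^{(20-b_i)/2}$ times the Satake parameters of $\sigma_i$. We use three facts about $\sigma_i$ and $r_i$.
\begin{itemize}
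\item[(A)] All local components $\sigma_{i,p}$ are tempered. If $r_i$ is unramified at $p\neq\ell$, then so is $\sigma_i$ (\cite{Caraiani} and \cite{BLGGT}, Theorem 2.1.1).
\item[(B)] The representation $r_i$ is irreducible for a set of primes $\ell$ of positive density (\cite{PT}, Theorem D).
\item[(C)] If $\sigma_i$ is unramified at all primes and $w_i\leq18$, then $\sigma_i$ is one of $1,\Delta_{11},\Delta_{15},\Delta_{17}$ (\cite{CL}, Theorem F). Here $\Delta_w$ is the representation of $\GL_2$ attached to the level one cusp form of weight $w+1$. It is symplectic of motivic weight $w$.
\end{itemize}

The next theorem combines the work of Arthur, Ta\"ibi and Zhu. We write $\varepsilon(\cdot)$ for the root number.

\begin{theorem}\label{thm:input}
Suppose that $W^k(\pi)\neq0$ for some $k$. Then there is a parameter $\psi$ with $\pi_p\in\Pi_{\psi_p}$ for all $p$, and a block $\sigma_i[b_i]$ of $\psi$, independent of $\ell$, such that the following hold.
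\begin{enumerate}
\item We have $W^k(\pi)\neq 0$ exactly for $k=20-b_i+2j$ with $0\leq j<b_i$. In this case its semisimplification is the Tate twist $r_i(-j)$.
\item If $n_i=1$, then $\pi^K\otimes W^k(\pi)$ is of Hodge type $(k/2,k/2)$.
\item We have
\begin{equation}\label{eq:sign}
\prod_{j\neq i}\varepsilon(\sigma_i\times\sigma_j)^{\min(b_i,b_j)}=(-1)^{e_i+1}\prod_p\langle s_i,\pi_p\rangle.
\end{equation}
\end{enumerate}
\end{theorem}

We call $\sigma_i[b_i]$ the \emph{active block} of $\pi$.

\begin{proof}
We explain how to read this off from the references. Since $G$ is split at all primes, the multiplicity formula of \cite{Taibi} applies. It says that $\pi_\infty\otimes\pi$ occurs in the discrete spectrum with parameter $\psi$ if and only if $\langle\cdot,\pi_\infty\rangle\prod_p\langle\cdot,\pi_p\rangle$ is Arthur's character $\varepsilon_\psi$. The value $\varepsilon_\psi(s_j)$ is given by the left hand side of \eqref{eq:sign}, with $j$ in place of $i$ (\cite{CL}, section 8.3).

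We regard $G$ as a pure inner form of the split group $\SO((10U\oplus\Z z)\otimes\Q)$. By \eqref{eq:local} the twist is trivial at all primes. At infinity the packet is an Adams--Johnson packet, whose characters are restrictions of those of the discrete series (\cite{Taibi}, section 3.2). Write $L\otimes\R$ as an orthogonal sum of ten definite planes and a positive line, with only the $t$-th plane negative. This defines a member $A_t$ of the packet, and every member arises in this way. For the generic discrete series of the split form, of signature $(11,10)$, all simple roots are non-compact. So there the negative planes are those of even index. The character of $A_t$ records where the two patterns differ:
\[
\langle s_j,A_t\rangle=\begin{cases}(-1)^{e_j+1}&\text{if }t\in I_j,\\ (-1)^{e_j}&\text{otherwise.}\end{cases}
\]
The $p$-adic packets are multiplicity free \cite{Moeglin,Xu}. Hence the $A_t$ which occur with a given $\pi$ are those with $t$ in a single set $I_i$, and \eqref{eq:sign} holds for this $i$.

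If $n_i=1$, the Levi subgroup of $A_t$ is the product of $\SO(b_i-1,2)$ and a compact group. Its cohomology then has only diagonal Hodge types \cite{VZ}, which gives item 2. Item 1 is the decomposition of $\IH^k$ as a Hecke--Galois module in \cite{Zhu}, section 9.8.
\end{proof}

As a check on the sign, note that \eqref{eq:sign} forbids the first block to be active for each of the unramified parameters $\Delta_{11}[9]\boxplus1[2]$, $\Delta_{15}[5]\boxplus1[10]$ and $\Delta_{17}[3]\boxplus1[14]$. Otherwise they would give holomorphic forms on the unirational variety $\F_2$.

Finally we need good reduction.
\begin{itemize}
\item[(D)] Let $Y$ be an orthogonal Shimura variety over $\Q$ whose level is hyperspecial at $p\neq\ell$. Then the $\ell$-adic cohomology of $Y_{\overline{\Q}}$ is unramified at $p$.
\end{itemize}
Indeed, this cohomology injects into that of a $\GSpin$ Shimura variety with neat level hyperspecial at $p$. That variety has a smooth model over $\Z_p$ with a smooth compactification whose boundary is a relative normal crossing divisor (\cite{MP}, and \cite{KM} for $p=2$; see also \cite{LS}).

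\section{Heegner divisors of good reduction}

In this section we show that cohomology classes of $X$ of low degree are detected on subvarieties which have good reduction at all primes dividing $2d$.

For $x\in L'$ with $(x,x)>0$ let $\D_x\subset\D$ be the divisor orthogonal to $x$. Let $Y_x$ be the Shimura variety of $G_x=\SO(x^\perp)$ of level $K\cap G_x(\A_f)$. It comes with a morphism $Y_x\to X$ defined over $\Q$, and one of its components is a quotient of $\D_x$. For $\beta\in L'/L$ and $m>0$, the Heegner divisor $H(\beta,m)$ on $X$ is the image of the sum of the $\D_x$ with $x\in\beta+L$ and $(x,x)/2=m$. Let $\lambda\in H^2(X,\Q)$ be the class of the bundle of modular forms of weight $1$.

\begin{proposition}\label{prop:good}
Let $x\in\gamma+L$ have positive norm. Then the level of $Y_x$ is hyperspecial at every prime $p\mid 2d$.
\end{proposition}

\begin{proof}
Put $y=2dx=z+2dv$ with $v\in L$. Then $(y,L)\subset 2d\Z$. Since $(z,v)\in2d\Z$ and $(v,v)$ is even, we have $(y,y)=2du$ with $u\equiv1\bmod 4d$. For $p\mid2d$ the number $u$ is a $p$-adic unit, so $y$ splits off:
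\[
L\otimes\Z_p=\Z_py\oplus M_p.
\]
Comparing determinants shows that the even lattice $M_p$ is unimodular. Its isometries act trivially on the discriminant group of $L\otimes\Z_p$. Hence the level of $Y_x$ at $p$ is $\SO(M_p)$, which is hyperspecial.
\end{proof}

\begin{proposition}\label{prop:lambda}
The class $\lambda$ is a rational linear combination of the classes of the divisors $H(\gamma,m)$, $m>0$.
\end{proposition}

\begin{proof}
Let $\phi$ be a linear form on $H^2(X,\Q)$ which vanishes on all $H(\gamma,m)$. We have to show that $\phi(\lambda)=0$. By \cite{Borcherds,McGraw} the series
\[
f=\sum_{\beta\in L'/L}f_\beta\mathfrak{e}_\beta=-\phi(\lambda)\mathfrak{e}_0+\sum_{\beta}\sum_{m>0}\phi(H(\beta,m))q^m\mathfrak{e}_\beta
\]
is a modular form of weight $21/2$ for the Weil representation of $L$. Since $\gamma\neq0$ in $L'/L$, the component $f_\gamma$ vanishes identically. The transformation law under $\tau\mapsto-1/\tau$ therefore gives
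\[
\sum_{\beta\in L'/L}e^{-2\pi i(\beta,\gamma)}f_\beta=0.
\]
The constant term of the left hand side is $-\phi(\lambda)$.
\end{proof}

Let
\[
\res\colon H^k(X)\to\prod_x H^k(Y_x)
\]
be the pull-back, where $x$ runs through the vectors of positive norm in $\gamma+L$. On $\ell$-adic cohomology it is Galois equivariant. The proof of the next proposition follows the method used for restriction maps by Oda and Venkataramana (cf.\ \cite{Venkataramana}).

\begin{proposition}\label{prop:res}
The map $\res$ is injective for $k\leq16$. For $k\leq18$ it is non-zero on the class of every non-zero holomorphic $k$-form on a smooth projective model of $X$.
\end{proposition}

\begin{proof}
Let $k\leq16$ and $\res(\alpha)=0$. Each $H(\gamma,m)$ is a rational combination of push-forwards of components of the $Y_x$. By the projection formula and Proposition \ref{prop:lambda} we get $\lambda\cup\alpha=0$ in $H^{k+2}(X)$. By \eqref{eq:IH} we may view $\alpha$ as an element of $\IH^k$, and then $\lambda\cup\alpha=0$ in $\IH^{k+2}$ because $k+2\leq18$. The class $\lambda$ is ample on the Baily--Borel compactification, so the hard Lefschetz theorem gives $\alpha=0$.

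Now let $\omega\neq0$ be a holomorphic $k$-form with $k\leq18$, and view it as a form on $\D$. Suppose that its pull-back to $\D_x$ is zero for all $x\in\gamma+L$ of positive norm. The directions of the vectors in $\gamma+L$ are dense. By continuity, the same then holds for all real vectors $x$ of positive norm.

A point of $\D$ is a negative plane $P\subset L\otimes\R$. The tangent space there is $P^\perp\otimes\C$, and for $x\in P^\perp$ the tangent space of $\D_x$ is the hyperplane orthogonal to $x$. Thus $\omega$ vanishes on the $19$ coordinate hyperplanes of an orthonormal basis of $P^\perp$. As $k\leq18$, this forces $\omega=0$ at $P$. Since $P$ was arbitrary, this is a contradiction.

So $\omega$ pulls back to a non-zero holomorphic form on a smooth projective model of some $Y_x$. Such a form has a non-zero cohomology class on every dense Zariski open subset, by Deligne's theory of logarithmic forms. Hence $\res(\omega)\neq0$.
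\end{proof}

\section{Vanishing below the middle degree}\label{sec:vanishing}

We first restrict the active blocks to a short list and then use the sign condition \eqref{eq:sign}.

\begin{proposition}\label{prop:levelone}
Let $k\leq18$ and suppose that $\res$ is non-zero on $\pi^K\otimes W^k(\pi)$. If $\sigma_i[b_i]$ is the active block of $\pi$, then $\sigma_i$ is one of $1,\Delta_{11},\Delta_{15},\Delta_{17}$.
\end{proposition}

\begin{proof}
Let $p$ be a prime. By (B) we can choose $\ell\neq p$ such that $r_i$ is irreducible. By Theorem \ref{thm:input}, $W^k(\pi)$ is then a Tate twist of $r_i$. By \eqref{eq:IH} it occurs in $H^k(X)$, and by assumption it also occurs in $H^k(Y_x)$ for some $x\in\gamma+L$.

If $p\nmid2d$, the level of $X$ is hyperspecial at $p$. If $p\mid2d$, the level of $Y_x$ is hyperspecial at $p$ by Proposition \ref{prop:good}. In both cases (D) shows that $r_i$ is unramified at $p$. By (A), so is $\sigma_i$.

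Thus $\sigma_i$ is unramified at all primes. From $20-b_i\leq k\leq18$ and \eqref{eq:weight} we get $w_i\leq18$, and (C) applies.
\end{proof}

\begin{proposition}\label{prop:sign}
Let $w\in\{11,15,17\}$ and $b\geq4$. Then $\Delta_w[b]$ is not the active block of any $\pi$ with $\pi^K\neq0$.
\end{proposition}

\begin{proof}
Suppose that $\sigma_i[b_i]=\Delta_w[b]$ is active. Then $b$ is odd, so $b\geq5$, and \eqref{eq:weight} leaves the cases
\[
(w,b)=(11,5),\ (11,7),\ (11,9),\ (15,5).
\]
The set $I_i$ is an interval of length $b$ centred at $(21-w)/2$, which is $5$ or $3$. Since the centre is odd, $e_i$ is even.

At each prime the local parameter of $\Delta_w$ is a sum $\mu\oplus\mu^{-1}$ of two characters. So $s_i$ lies in a one-dimensional torus centralizing $\psi_p$, and $\langle s_i,\pi_p\rangle=1$. Equation \eqref{eq:sign} becomes
\[
\prod_{j\neq i}\varepsilon(\Delta_w\times\sigma_j)^{\min(b,b_j)}=-1.
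\]
If $b_j$ is odd, then $\sigma_j$ is symplectic and the root number is $1$ (\cite{Arthur}, Theorem 1.5.3). If $b_j$ is even and less than $b$, the exponent is even. Hence there is a block $\sigma_j[b_j]$ with $b_j$ even, $b_j>b$ and $\varepsilon(\Delta_w\times\sigma_j)=-1$.

From $2b+n_jb_j\leq20$ we get $b=5$, $n_j=1$ and $b_j\in\{6,8,10\}$. So $\sigma_j=\chi$ is a character of order at most $2$. The cusp forms of weights $12$ and $16$ have root number $1$, so $\chi\neq1$. Therefore $\chi$ is ramified at some prime $p$.

The blocks of $\psi$ other than $\Delta_w[5]$ and $\chi[b_j]$ have total dimension at most $4$, and $\psi_p$ is bounded by (A). Thus $\psi_p$ satisfies the assumptions of Lemma \ref{lem:local} below. It follows that $\pi_p$ has no non-zero vector fixed by $\SO(10U\otimes\Z_p)$. This contradicts $\pi^K\neq0$.
\end{proof}

We still have to prove the local statement. Let $G_m$ be the split group $\SO_{2m+1}(\Q_p)$ of the quadratic space $(mU\oplus\Z z)\otimes\Q_p$. A bounded Arthur parameter for $G_m$ is a sum of terms $\rho\boxtimes S_a\boxtimes S_b$. Here $\rho$ is a unitary supercuspidal representation of a general linear group, $S_a$ is the $a$-dimensional representation of Deligne's $\mathrm{SL}_2$, and $S_b$ is that of Arthur's $\mathrm{SL}_2$. For a character $\xi$ of $\Q_p^\times$ we write $\Jac_\xi\pi\neq0$ if the normalized Jacquet module of $\pi$ along $\GL_1\times G_{m-1}$ has a constituent $\xi\otimes\pi'$. We use the following results.
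\begin{itemize}
\item[(E)] Let $\Lambda(\pi)$ be the extended cuspidal support of $\pi$, a multiset of representations $\rho|\cdot|^y$ with $y\in\R$ (see \cite{Moeglin,Xu,Xu2}). If $\tau\otimes\pi_0$ occurs in a Jacquet module of $\pi$, then $\Lambda(\pi)$ is the sum of $\Lambda(\pi_0)$ and the cuspidal supports of $\tau$ and $\tau^\vee$. If $\pi\in\Pi_\psi$, each summand $\rho\boxtimes S_a\boxtimes S_b$ contributes the $\rho|\cdot|^{u+v}$ with $u=\frac{a-1}2,\dots,\frac{1-a}2$ and $v=\frac{b-1}2,\dots,\frac{1-b}2$. If $\pi$ is generic and supercuspidal, all exponents $y$ are $0$.
\item[(F)] Let $\pi\in\Pi_\psi$ and $\Jac_{\chi|\cdot|^y}\pi\neq0$ with $\chi$ unitary. If $\psi$ has good parity, then $\psi$ has a summand $\chi\boxtimes S_a\boxtimes S_b$ with $y=(a-b)/2$ (\cite{Xu}, Proposition 8.3). The summands of bad parity are added by parabolic induction. So in general the only further possibility is that $|y|\leq(a+b-2)/2$ for such a summand.
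\item[(G)] The generic constituent of a standard module of $G_m$ is a subrepresentation \cite{Hanzer}.
\end{itemize}

\begin{lemma}\label{lem:local}
Let $\psi=(\chi\boxtimes S_1\boxtimes S_b)\oplus\psi'$ be a bounded Arthur parameter for $G_m$, where $\chi$ is a ramified quadratic character and $b$ is even. Suppose that $a'+b'-1<b$ for every summand $\rho\boxtimes S_{a'}\boxtimes S_{b'}$ of $\psi'$. Then no $\pi\in\Pi_\psi$ has a non-zero vector fixed by $\SO(mU\otimes\Z_p)$.
\end{lemma}

\begin{proof}
Suppose that $v\in\pi$ is such a vector. We first show:
\begin{quote}
$(*)$ For some $0\leq a\leq m$, the Jacquet module of $\pi$ along $\GL_a\times G_{m-a}$ has a constituent $\tau\otimes\pi_0$ with $\tau$ unramified and $\pi_0$ generic.
\end{quote}
For this we use the mirabolic theory of \cite{GPSR}, in the way it is applied to paramodular vectors in \cite{RS}.

Let $H=\SO(mU\otimes\Q_p)$ and let $Z$ be the unipotent radical of its Siegel parabolic. The $H$-module generated by $v$ has an irreducible quotient, and this embeds into an unramified principal series. The image of $v$ is a spherical vector, so its value at the identity is non-zero. Since taking $Z$-coinvariants is exact, $v$ has non-zero image in $\pi_Z$. This image is fixed by $\GL_m(\Z_p)$.

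The quotient of the Siegel parabolic of $G_m$ by $Z$ is the mirabolic group $P_{m+1}=\GL_m\ltimes\Q_p^m$. By \cite{BZ}, section 3.5, the $P_{m+1}$-module $\pi_Z$ has a filtration with quotients
\[
\text{c-Ind}_{\GL_aN_a}^{P_{m+1}}(E_a\otimes\theta),\qquad E_a=(\pi_Z)_{N_a,\theta},\qquad 0\leq a\leq m.
\]
Here $N_a$ is the group of matrices $\left(\begin{smallmatrix}1_a&*\\0&n\end{smallmatrix}\right)$ with $n$ upper triangular unipotent, and $\theta$ is a generic character of $n$. The preimage of $N_a$ in $G_m$ is the product of the unipotent radical belonging to $\GL_a\times G_{m-a}$ and a maximal unipotent subgroup of $G_{m-a}$. So, up to an unramified twist, $E_a$ is the space of Whittaker coinvariants for $G_{m-a}$ of the Jacquet module of $\pi$.

One of the quotients contains a non-zero function fixed by $\GL_m(\Z_p)$. By the Iwasawa decomposition, this function is non-zero at some diagonal matrix of $\GL_m$ whose first $a$ entries are $1$. Such a matrix commutes with $\GL_a$, so the value there is a vector of $E_a$ fixed by $\GL_a(\Z_p)$. Taking Whittaker coinvariants and taking $\GL_a(\Z_p)$-invariants are exact functors. This proves $(*)$.

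Put $y_0=(b-1)/2$ and $\xi=\chi|\cdot|^{y_0}$. By (E) and the assumption on $\psi'$, the character $\xi$ is the only element of $\Lambda(\pi)$ with exponent at least $y_0$. It is ramified and $\tau$ is unramified, so $\xi\in\Lambda(\pi_0)$. Write the cuspidal support of $\pi_0$ as
\[
\rho_1|\cdot|^{y_1},\dots,\rho_s|\cdot|^{y_s};\ \pi_c\qquad\text{with }y_1\geq\dots\geq y_s\geq0.
\]
Then $\pi_c$ is generic, so (E) gives $\rho_1|\cdot|^{y_1}=\xi$. The representation $\rho_1|\cdot|^{y_1}\times\dots\times\rho_s|\cdot|^{y_s}\rtimes\pi_c$ is a direct sum of standard modules. By (G) it contains its generic constituent $\pi_0$ as a subrepresentation. Frobenius reciprocity gives $\Jac_\xi\pi_0\neq0$.

Hence the Jacquet module of $\pi$ along $\GL_{a+1}\times G_{m-a-1}$ has a constituent $\tau'\otimes\pi_1$ such that $\tau\otimes\xi$ occurs in a Jacquet module of $\tau'$. As $\xi$ is ramified and $\tau$ is unramified, we have $\tau'\cong\tau\times\xi\cong\xi\times\tau$. It follows that $\Jac_\xi\pi\neq0$.

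This contradicts (F). Indeed, the summand $\chi\boxtimes S_1\boxtimes S_b$ has good parity and only allows the exponent $-y_0$, while the summands of $\psi'$ only allow exponents less than $y_0$.
\end{proof}

We can now prove the two vanishing theorems.

\begin{theorem}\label{thm:cohomology}
Let $d\geq1$ and $k\leq16$. Then $H^k(\F_{2d},\Q)$ is zero if $k$ is odd, and is pure of Hodge type $(k/2,k/2)$ if $k$ is even.
\end{theorem}

\begin{proof}
By \eqref{eq:IH} it suffices to consider a non-zero summand $\pi^K\otimes W^k(\pi)$ of $\IH^k$. Let $\sigma_i[b_i]$ be its active block. Then $b_i\geq20-k\geq4$. By Propositions \ref{prop:res} and \ref{prop:levelone}, $\sigma_i$ is one of $1,\Delta_{11},\Delta_{15},\Delta_{17}$. Proposition \ref{prop:sign} leaves only $\sigma_i=1$. Then $b_i$ is even. By Theorem \ref{thm:input}, $k$ is even and the summand has type $(k/2,k/2)$.
\end{proof}

\begin{theorem}\label{thm:forms}
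Let $d\geq1$. Then $h^{k,0}(\F_{2d})=0$ unless $k\in\{0,17,19\}$.
\end{theorem}

\begin{proof}
The holomorphic $k$-forms on a smooth projective model of $X$ make up the $(k,0)$-part of $\IH^k$, and they inject into $H^k(X)$. For $0<k\leq16$ the claim therefore follows from the proof of Theorem \ref{thm:cohomology}.

Let $k=18$. The $(18,0)$-part of $\IH^{18}$ is stable under the Hecke algebra. If it is non-zero, some summand $\pi^K\otimes W^{18}(\pi)$ contains a non-zero holomorphic form. By Propositions \ref{prop:res} and \ref{prop:levelone}, its active block $\sigma_i[b_i]$ has $\sigma_i\in\{1,\Delta_{11},\Delta_{15},\Delta_{17}\}$. Since $b_i\equiv k\bmod2$, the representation $\sigma_i$ is orthogonal, so $\sigma_i=1$. But then the summand has type $(9,9)$, a contradiction.
\end{proof}

We remark that our argument does not determine the classes in degrees $17$ and $18$ which are not holomorphic. For these we have not shown that $\res$ is injective.

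\section{Construction of holomorphic $17$-forms}

We obtain $17$-forms on $\F_{2d}$ by restriction from a single modular variety of dimension $27$. Put
\[
N=E_8\oplus A_1,\qquad S_0=U\oplus2E_8,\qquad S=S_0\oplus N,\qquad M=U\oplus S.
\]
By \cite{HM}, Theorem 1.1, there is a non-zero holomorphic $17$-form $\omega$ on the domain of $M$ which is invariant under $\Or^+(M)$. The idea of restricting it to subvarieties is raised in the introduction of \cite{HM}, for the unimodular lattice of signature $(26,2)$.

Every $x\in N$ with $(x,x)=2d$ defines an embedding of $L=U\oplus S_0\oplus\Z z$ into $M$ by $z\mapsto x$. An element of $\widetilde{\Or}{}^+(L)$, extended by the identity on $L^\perp$, preserves $M$. So the pull-back $\omega_x$ of $\omega$ to $\D$ is invariant under $\widetilde{\Or}{}^+(L)$. By Pommerening's extension theorem (\cite{Pommerening} and \cite{HM}, Proposition 2.2), it defines a holomorphic form on a smooth projective model of $\F_{2d}$.

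To compare the forms $\omega_x$ we use the Fourier expansion of $\omega$ on the tube domain in $S\otimes\C$. With $e(t)=e^{2\pi it}$ it reads
\[
\omega=\sum_{l\in S'}a(l)\,e((l,Z)),\qquad a(l)\in\textstyle\bigwedge^{17}(S\otimes\C)^*.
\]
We have $a(gl)=g\,a(l)$ for $g\in\Or^+(S)$. By the Koecher principle, $a(l)=0$ unless $(l,l)\leq0$ (\cite{Ma}, chapter 3). Let $a_0(l)$ be the restriction of $a(l)$ to $S_0\otimes\C$, a space of dimension $18$.

\begin{proposition}\label{prop:coefficient}
There are $\mu\in S_0$ and a non-zero $\nu\in N'$ with $a_0(\mu+\nu)\neq0$.
\end{proposition}

\begin{proof}
By Borel's density theorem, $\SO^+(S)$ is Zariski dense in $\SO(S\otimes\C)$. The representations $S\otimes\C$ and $\bigwedge^{17}(S\otimes\C)^*$ of this group are irreducible and non-trivial. Hence $a(0)=0$, and there is some $l\neq0$ with $a(l)\neq0$.

Consider the following two conditions on $g\in\SO(S\otimes\C)$: the vector $gl$ does not lie in $S_0\otimes\C$, and the form $g\,a(l)$ has non-zero restriction to $S_0\otimes\C$. Both are Zariski open, and by irreducibility each can be satisfied. So some $g\in\SO^+(S)$ satisfies both. Write $gl=\mu+\nu$.
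\end{proof}

\begin{theorem}\label{thm:existence}
We have $h^{17,0}(\F_{2d})\to\infty$ as $d\to\infty$. In particular $H^{17}(\F_{2d},\Q)\neq0$ for all but finitely many $d$.
\end{theorem}

\begin{proof}
Fix $\mu$ as in Proposition \ref{prop:coefficient} and let
\[
\Sigma=\{\nu\in N' : a_0(\mu+\nu)\neq0\}.
\]
This set is finite by the Koecher principle, and it contains a non-zero vector. Let $\nu_0\in\Sigma$ have maximal norm. Let $C\subset N\otimes\R$ be the open cone of all $x$ with $(\nu_0,x)>(\nu,x)$ for every other $\nu\in\Sigma$. It is non-empty because it contains $\nu_0$.

Let $x\in N\cap C$ with $(x,x)=2d$. We use coordinates $Z_0+tz$ on the tube domain of $L$, where $Z_0\in S_0\otimes\C$ and $t\in\C$. Take the part of $\omega_x$ which does not involve $dt$. Its coefficient at $e((\mu,Z_0))$ is
\[
\sum_{\nu\in\Sigma}a_0(\mu+\nu)\,e((\nu,x)t).
\]
This is a Laurent polynomial in $e(t)$ of degree exactly $(\nu_0,x)$. Forms $\omega_x$ with different values of $(\nu_0,x)$ are therefore linearly independent.

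It remains to see that the number of these values tends to infinity. Since $N$ contains $E_8$, it has at least $240d^3$ vectors of norm $2d$. Let $P$ be a homogeneous harmonic polynomial of positive degree on $N\otimes\R$. The theta series of $N$ with coefficients $P$ is a cusp form of weight $9/2+\deg P$, so Hecke's bound gives
\[
\sum_{x\in N,\ (x,x)=2d}P\big(x/\sqrt{2d}\big)=O(d^{9/4}).
\]
By Weyl's criterion the points $x/\sqrt{2d}$ become equidistributed on the unit sphere. As $\nu_0\neq0$, the function $(\nu_0,\cdot)$ takes infinitely many values on the intersection of $C$ with this sphere. Hence, for any given $r$ and all large $d$, it takes at least $r$ different values on the vectors $x\in N\cap C$ of norm $2d$. This gives $h^{17,0}(\F_{2d})\geq r$.

The last claim follows because holomorphic forms on a smooth projective model inject into the cohomology of $\F_{2d}$.
\end{proof}

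\end{document}
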